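\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\bG}{\mathbf G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\no}[1]{\vskip.3cm\noindent{\bf #1}}

\title[Tensor ideals of morphisms]{Tensor Ideals of Morphisms and a Geometric Filtration of the Category of Tilting Modules}
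\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A tensor ideal of morphisms between tilting modules is in general not determined by the objects it contains. We show that it is determined by them up to nilpotents: some tensor power of any morphism generates the same ideal as an object. This holds for semisimple groups and for quantum groups, when the characteristic or the order of the root of 1 exceeds the Coxeter number. It leads to a classification of all prime tensor ideals. For a quantum group there is exactly one for each nilpotent orbit. For an algebraic group they are given by a recursion through reductive centralizers. The statement on tensor powers fails for $SL_4$ in characteristic 2.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\cT$ be the category of tilting modules of a semisimple group in characteristic $p$, or of a quantum group at a root of 1. Monoidal quotients of $\cT$ give rise to the Verlinde categories and their non-semisimple relatives [BEO, N]. Such a quotient is defined by a tensor ideal of \emph{morphisms}, and the kernel of a monoidal functor to an abelian tensor category is a prime ideal. For $SL_2$ all tensor ideals are generated by objects and are known [Co1]. Already for $SL_3$, different ideals can contain the same objects (see 3.2). So a knowledge of cells or of support varieties does not by itself describe the prime ideals.

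For quantum groups, the ideals of objects were found by Ostrik [O] and related to nilpotent orbits by Bezrukavnikov [B]. Ideals of morphisms were studied by Coulembier, Etingof and Ostrik [CEO]. Their work, recently completed by Coulembier [Co2], shows that the kernels of functors to abelian tensor categories correspond to the nilpotent orbits. This leaves the question whether there are other prime ideals. For algebraic groups of higher rank, the closest result known to us is Newton's construction of one series of such kernels [N]. We determine all prime ideals in both settings, above the Coxeter number (Theorem 1.5 in section 1). The main point is a Nullstellensatz for morphisms, which is false in small characteristic (Proposition 3.3).

The method comes from Xi [X]. He compares the filtrations of an affine Hecke algebra by orbit closures and by cells. To do so he takes a highest term violating the expected inclusion, and detects it on the standard modules of the corresponding orbit. We filter $\cT$ by orbit closures, and replace the standard modules by the fibre of Frobenius kernel cohomology at a point of the orbit. Xi's argument then applies to complexes (2.3). His standard modules separate the elements of a cell, because the asymptotic ring is semisimple. Our fibres do not separate morphisms, and the new step is to prove that what they miss is nilpotent (2.6, 2.7). The fibres are controlled by theorems of Achar--Riche and Achar--Hardesty. The recursive shape of the answer is the one predicted for cells of objects in [AHR2].

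\section{Tilting modules and tensor ideals}

\noindent{\bf 1.1.} Fix a root system, and let $h$ be the largest Coxeter number of its components. We treat two cases together.

In the \emph{modular case}, $k$ is algebraically closed of characteristic $p>h$, $\bG$ is the simply connected semisimple group over $k$, $\bG_1$ is its Frobenius kernel, and $G=\bG/\bG_1$.

In the \emph{quantum case}, $k=\mathbb C$ and $\bG$ is Lusztig's quantum group of simply connected type at a root of 1 of odd order $\ell>h$. We assume that $\ell$ is prime to the index of connection, and prime to 3 if there is a component $G_2$. Here $\bG_1$ is the small quantum group, $G$ is the simply connected complex group, and modules are of type 1.

A $G$-module $M$ pulls back to a $\bG$-module $M^{(1)}$. Let $\cT$ be the category of finite-dimensional tilting $\bG$-modules. It is rigid, braided and Krull--Schmidt, with unit $k$. The category $\cD=D^b(\mathrm{Rep}\,\bG)$ is equivalent to $K^b(\cT)$. Each object of $\cD$ is represented by a unique \emph{minimal} complex of tilting modules, that is, one whose differentials lie in the radical of $\cT$.

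\no{1.2.} The following applies to $\cT$ and to the categories $\Tilt(F)$ in 1.4. A \emph{tensor ideal} $\cJ$ is a collection of subspaces of the Hom spaces, closed under composing and tensoring with arbitrary morphisms. It is \emph{radical} if $f^{\otimes n}\in\cJ$ implies $f\in\cJ$. It is \emph{prime} if it is proper and $f\otimes g\in\cJ$ implies $f\in\cJ$ or $g\in\cJ$. We write $\langle f\rangle$ for the ideal generated by $f$.

A \emph{thick ideal} is a class of objects closed under sums, summands and tensoring with arbitrary objects. Prime thick ideals are defined in the obvious way. The class $\Ob\cJ=\{T\mid \id_T\in\cJ\}$ is a thick ideal. Since $T$ is a summand of $T\otimes T^*\otimes T$, a thick ideal containing $T^{\otimes n}$ contains $T$.

A morphism $f:X\to X'$ corresponds to $f^\sharp:k\to X'\otimes X^*$, and $\langle f\rangle=\langle f^\sharp\rangle$. By [Co1], tensor ideals are the same as subfunctors of $\Hom(k,-)$. In particular, for $f:k\to X$ the morphisms with source $k$ in $\langle f\rangle$ are the composites $\phi f$.

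\vskip3mm
(a) We have $\langle f\rangle=\langle\id_T\rangle$ for some $T$ if and only if $f\in\langle f\otimes f\rangle$.

{\it Proof.} The condition is necessary because $\langle \id_T\rangle=\langle\id_{T\otimes T}\rangle$. Conversely, let $f:k\to X$ satisfy $f=\phi(f\otimes f)$. Then $f=\psi f$ with $\psi=\phi(f\otimes \id_X)\in\langle f\rangle$. By Fitting's lemma, a power of $\psi$ is invertible on a summand $T$ of $X$ and zero on a complement. So $\id_T\in\langle f\rangle$ and $f$ factors through $T$.

\no{1.3.} Let $\cN$ be the nilpotent cone in $\g=\Lie G$. Let $z\in\Gm$ act on $\g$ by $z^{-2}$. Then $H^\bullet(\bG_1,k)=k[\cN]$ as graded $G$-algebras. For $C\in\cD$ we regard $H^\bullet(\bG_1,C)$ as a $G\times\Gm$-equivariant coherent sheaf on $\cN$.

For a closed $G$-stable subset $A$ of $\cN$, let $\cD_A$ consist of the $C\in\cD$ such that $H^\bullet(\bG_1,C\otimes X)$ is supported in $A$ for all $X\in\cD$. This is a thick triangulated subcategory, closed under tensoring with $\cD$. Put $\cT_A=\cT\cap\cD_A$. A tilting module $T$ lies in $\cT_A$ if and only if $A$ contains $\supp T$, the support of $\Ext^\bullet_{\bG_1}(T,T)$. We have $\cT_A\otimes\cT_{A'}\subset\cT_{A\cap A'}$ and $\cT_\emptyset=0$.

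\no{1.4.} Let $O$ be a nilpotent orbit. Choose $e\in O$ and an associated cocharacter $\tau$ (see [J2, \S5]). The $\tau$-weight spaces of a $G$-module $M$ are denoted by $M(j)$, so that $e\in\g(2)$. The centralizer of $e$ is $G^e=F\ltimes R$. Here $F=F_O$ is the centralizer of $\tau$ in $G^e$, and $R$ is connected unipotent with $\Lie R\subset\g(\ge1)$. The stabilizer of $e$ in $G\times\Gm$ is $\Gm\ltimes G^e$, where $\Gm$ is embedded by $z\mapsto(\tau(z),z)$.

The group $F^\circ$ is reductive and $|F/F^\circ|$ is invertible in $k$. The tilting $F$-modules form a rigid symmetric monoidal category $\Tilt(F)$, with $K^b(\Tilt F)=D^b(\mathrm{Rep}\,F)$ (see [AHR2, AHR3]). Tilting $G$-modules restrict to tilting $F$-modules [AH3]. In the quantum case all $F$-modules are tilting, and the only prime ideal of $\Tilt(F)$ is $0$.

\no{Theorem 1.5.} Assume that we are in one of the two cases of 1.1.

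(a) For every morphism $f$ in $\cT$ there are $n\ge1$ and $T\in\cT$ such that $\langle f^{\otimes n}\rangle=\langle\id_T\rangle$.

(b) The map $\cJ\mapsto\Ob\cJ$ is a bijection from the radical tensor ideals of $\cT$ to the thick ideals. It restricts to a bijection between the prime ones.

(c) The prime tensor ideals $\cJ$ of $\cT$ are in bijection with the pairs $(O,\cQ)$, where $O$ is a nilpotent orbit and $\cQ$ is a prime tensor ideal of $\Tilt(F_O)$. The closure $\bar O$ is the smallest $A$ with $\cT_A\not\subset\Ob\cJ$. In particular, in the quantum case the prime tensor ideals are in bijection with the nilpotent orbits.

\section{Proof of the theorem}

\noindent{\bf 2.1.} We begin with the results that will be quoted. For a $G\times\Gm$-variety $X$, let $D(X)$ be the bounded derived category of equivariant coherent sheaves. For a stable open subset $X'$, the category $D(X')$ is the Verdier quotient of $D(X)$ by the objects supported outside $X'$ [AB]. The grading shift is $(M\langle n\rangle)_j=M_{n+j}$, and we put $\{n\}=[n]\langle-n\rangle$. Let $\pi:\tilde\cN\to\cN$ be the Springer resolution. Direct and inverse images are derived.

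By the \emph{principal part} of $\cD$ we mean the sum of the blocks containing the modules $M^{(1)}$. There are no $\bG_1$-extensions between it and the other blocks. The next statement is due to [AR] in the modular case and to [ABG] in the quantum case; see also [AHR1].

\vskip3mm
(a) There is a triangulated functor $\Psi:D(\tilde\cN)\to\cD$ whose image generates the principal part. It satisfies $\Psi\cO=k$ and $\Psi(\cF\{1\})\cong\Psi\cF$, and it induces isomorphisms, compatible with composition,
$$\bigoplus_m\Hom(\cF,\cF'\{m\})\cong\Hom_\cD(\Psi\cF,\Psi\cF'),$$
$$\bigoplus_{i+j=n}\Ext^i_{\tilde\cN}(\cF,\cF')_j\cong\Ext^n_{\bG_1}(\Psi\cF,\Psi\cF').$$
The second isomorphism is $G$-equivariant, and its left side uses non-equivariant Ext groups. It comes from the first and from $\Psi(\cF\otimes M)\cong\Psi\cF\otimes M^{(1)}$, by letting $M$ exhaust $k[G]$. For $\cF=\cF'=\cO$ we take it as the identification in 1.3.

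\vskip3mm
A tilting $F_O$-module $V$, with $R$ and $\Gm$ acting trivially, defines a vector bundle on $O$. Write $\underline V$ for its direct image on any open set in which $O$ is closed. The next statement is proved in [AH1, AH2]. The lifts $E$ come from [AHR1] in the modular case and from [B] in the quantum case.

\vskip3mm
(b) There is an additive subcategory $\mathscr S\subset D(\cN)$, closed under summands and under $\{\pm1\}$, with the following properties. It contains $\cO_\cN$, and $\Hom(S,S'[i])=0$ for $S,S'\in\mathscr S$ and $i>0$. Up to the shifts $\{n\}$, its indecomposable objects are objects $S(O,V)$, with $O$ an orbit and $V$ an indecomposable tilting $F_O$-module. The object $S(O,V)$ is supported on $\bar O$ and equals $\underline V$ away from $\bar O\setminus O$. Each indecomposable tilting module in the principal part has the form $\Psi E$, where $\pi_*E$ is zero or some $S(O,V)$. Each pair $(O,V)$ arises from exactly one such module.

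\vskip3mm
(c) If $\cF\in D(\tilde\cN)$ is supported on $\pi^{-1}(A)$, then $\Psi\cF\in\cD_A$.

{\it Proof.} Line bundles $\cL$ generate $D(\tilde\cN)$, so it suffices to consider $\Ext^\bullet_{\bG_1}(\Psi\cL,\Psi\cF)$. The algebra $H^\bullet(\bG_1,k)$ acts on this through a homomorphism $c:k[\cN]\to\Ext^\bullet_{\tilde\cN}(\cL,\cL)=k[\cN]$. The action is central, so $c(z)s=sz$ for all sections $s$ of $\cL$. These sections form a nonzero torsion-free module, hence $c=\id$. Now use (a).

\no{2.2.} Fix an orbit $O$. Let $U$ be the union of the orbits whose closure contains $O$. Put $Z=\cN\setminus U$ and $Y=Z\cup O$; both are closed.

Let $\mathfrak s$ be a graded complement to $[\g,e]$ in $\g$. Let $U^-$ be the unipotent group with Lie algebra $\g(\le-1)$ defined by $\tau$, and put $\Sigma=e+\g(\le1)$. As in [GG], the action map $U^-\times(e+\mathfrak s)\to\Sigma$ is an isomorphism. Indeed, it is equivariant for contracting $\Gm$-actions, and its differential at the fixed point is bijective by [J2, 5.8]. Similarly $G\times(e+\mathfrak s)\to\g$ is smooth. The slice $e+\mathfrak s$ misses $Z$, and meets $O$ only at $e$, transversally.

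For an equivariant sheaf $\cM$ on $\g$ put
$$\kappa(\cM)=\Gamma(\Sigma,\cM|_\Sigma)^{U^-}\cong\Gamma(e+\mathfrak s,\cM|_{e+\mathfrak s}).$$
The first description makes this an $F\times\Gm$-module. The second shows that $\kappa$ is exact and depends only on the restriction to $\g\setminus Z$. If that restriction is a vector bundle on $O$, then $\kappa(\cM)$ is its fibre at $e$.

For $C\in\cD$ let $\cH^j(C)$ be the weight $j$ part of $\kappa(H^\bullet(\bG_1,C))$. The $\cH^j$ form a cohomological functor to $F$-modules. By 2.1(a),
$$\cH^j(\Psi\cF)=\bigoplus_i\kappa(H^i(\pi_*\cF))_{j-i}.$$
For $T\in\cT_Y$ write $\cV(T)=\cH^0(T)$. Cup product gives natural $F$-maps
$$\mu_{T',T}:\cV(T')\otimes\cV(T)\to\cV(T'\otimes T).$$
More generally it gives maps $\cH^j(C)\otimes\cV(T)\to\cH^j(C\otimes T)$, commuting with connecting homomorphisms in $C$. A morphism $f:k\to T$ has a class $[f]\in\cV(T)^F$. We have $\cV(f\otimes\id)=\mu([f]\otimes-)$, and so $[f\otimes f']=\mu([f]\otimes[f'])$.

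Let $T\in\cT_Y$ lie in the principal part. By 2.1(b) we can write $T=\Psi E$ with $\pi_*E\in\mathscr S$ and $\pi_*E|_U=\underline{\cV(T)}$. We always choose lifts in this way. We obtain:

\vskip3mm
(a) For $T\in\cT_Y$, the module $\cV(T)$ is tilting and $\cH^j(T)=0$ for $j\ne0$. The functor $\cV$ vanishes on $\cT_Z$. If $T$ is indecomposable, then $\cV(T)$ is either zero, or indecomposable and determines $T$.

\vskip3mm
Suppose $g$ is a morphism between indecomposables and $\cV(g)$ is a nonzero isomorphism. By (a), $g$ can be regarded as an endomorphism. It is not nilpotent, so it is invertible. Thus $\cV$ preserves radicals.

For a bounded complex $C$ with terms in $\cT_Y$, the filtration by stupid truncations gives $\cH^j(C)=H^j(\cV(C^\bullet))$. This is compatible with morphisms and with the cup products above. A bounded complex of tilting $F$-modules with tilting cohomology is the sum of its cohomology and a contractible complex, since higher Ext groups between tilting modules vanish. Hence:

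\vskip3mm
(b) If $C$ is a minimal complex with terms in $\cT_Y$ and all $\cH^j(C)$ are tilting, then $\cV(C^\bullet)$ has zero differential and $\cV(C^j)=\cH^j(C)$.

\vskip3mm
(c) Let $T\in\cT_Y$ be indecomposable with $O\subset\supp T$. If an endomorphism $\theta$ of $T$ satisfies $[\theta^\sharp]=[\id_T^\sharp]$, then it is invertible.

{\it Proof.} The class $[\id_T^\sharp]$ is the unit of the fibre at $e$ of the algebra $\Ext^\bullet_{\bG_1}(T,T)$, so it is nonzero. It is fixed by $\cV(\theta\otimes\id)$, so $\theta$ is not nilpotent.

\vskip3mm
(d) For $S\in\mathscr S$, every morphism $\cO_U\to S|_U$ extends to $\cN$. In particular, for $T\in\cT_Y$ every element of $\cV(T)^F$ has the form $[f]$.

{\it Proof.} This is a standard argument with weight structures, cf.\ [Bo, IY]. Let $\mathscr S_Z$ consist of the objects of $\mathscr S$ supported on $Z$. By 2.1(b) and induction on the number of orbits, $\mathscr S_Z$ generates the objects supported on $Z$ as a thick subcategory. So each such object $K$ lies in a triangle $K'\to K\to K''$, where $K'$ (resp.\ $K''$) is an iterated extension of objects of $\mathscr S_Z[i]$ with $i\le0$ (resp.\ $i>0$).

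Represent the given morphism by a map $a:\cO\to S'$ and a triangle $S\to S'\to K$ with $K$ supported on $Z$. Since $\Hom(\cO,K'')=0$, the composite $\cO\to K$ lifts to $K'$. Since $\Hom(K',S[1])=0$, the map $K'\to K$ lifts to $S'$. The resulting map $\cO\to K'\to S'$ vanishes on $U$, and its difference with $a$ lifts to $S$. For the last assertion take $S=\pi_*E$.

\no{2.3.} We now run the argument of [X, 2.4] for complexes. Minimal complexes were used to compare ideals for quantum groups by Gruber [Gr].

\vskip3mm
(a) If $C\in\cD_A$, then the terms of its minimal complex lie in $\cT_A$.

{\it Proof.} Suppose not. Among the orbits outside $A$ which occur in the supports of the terms, choose a maximal one, $O$. Then all terms lie in $\cT_Y$, and $A\subset Z$. Let $m$ be the largest index with $O\subset\supp C^m$. Let $T$ be an indecomposable summand of $C^m$ whose support contains $O$, with inclusion $\iota$ and projection $\rho$.

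All $\cH^j(C\otimes T^*)$ vanish. So the complex $\cV(C^\bullet\otimes T^*)$ is exact, hence contractible. It is zero in degrees above $m$, so its differential into degree $m$ is a split surjection. By 2.2(d) there is $g:T\to C^{m-1}$ with $[(dg)^\sharp]=[\iota^\sharp]$. By 2.2(c), $\rho dg$ is invertible. This contradicts minimality.

\no{2.4.} We return to a fixed orbit $O$.

\vskip3mm
(a) The functor $\cV:\cT_Y\to\Tilt(F)$ is full. Every tilting $F$-module is isomorphic to $\cV(T)$ for some $T\in\cT_{\bar O}$.

{\it Proof.} Let $V$ be an indecomposable tilting $F$-module. Let $X=\Psi E\in\cT_Y$, and let $\phi:V\to\cV(X)$ be an $F$-map. Write $\bar\pi:\tilde\cN\to\g$ for the composite of $\pi$ with the inclusion. There are $\cM\in D(\g)$ and a map $\cM\to\bar\pi_*E$ which restrict on $\g\setminus Z$ to $\underline V$ and $\phi$. As $\g$ is smooth, $\bar\pi^*\cM$ is bounded. Put $C=\Psi\bar\pi^*\cM$. Then $C\in\cD_Y$ by 2.1(c), and adjunction gives a map $C\to X$.

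We have $\bar\pi_*\bar\pi^*\cM=\cM\otimes^L\cO_\cN$. Resolve $\cO_\cN$ by the Koszul complex on the basic invariants. These have degrees at least 4 and vanish on $O$. It follows that each $\cH^j(C)$ is a sum of copies of $V$, that $\cH^0(C)=V$, and that $C\to X$ induces $\phi$ on $\cH^0$.

Represent $C$ by its minimal complex. By 2.3(a) and 2.2(b), $\cV(C^0)=V$. So $C^0$ has an indecomposable summand $T\in\cT_Y$ with $\cV(T)=V$, and there is a map $T\to X$ inducing $\phi$.

If $X=0$, we may take $\cM$ supported on $\bar O$, and then $T\in\cT_{\bar O}$. This proves the second assertion. For fullness, let $T_1\in\cT_Y$ be indecomposable with $\cV(T_1)=V$. Apply the construction to $(\id,\phi):V\to\cV(T_1\oplus X)$. We get $a:T\to T_1$ and $b:T\to X$ with $\cV(a)=\id$ and $\cV(b)=\phi$. As $\cV$ preserves radicals, $a$ is invertible, and $ba^{-1}$ induces $\phi$.

\vskip3mm
Using (a) and 2.2(d), fix $D\in\cT_{\bar O}$ and $u:k\to D$ with $\cV(D)=k$ and $[u]=1$.

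\vskip3mm
(b) Let $T\in\cT_Y$ be indecomposable with $O\subset\supp T$. Then $u\otimes\id_T$ is a split injection. In particular, the support of every indecomposable tilting module is the closure of one orbit.

{\it Proof.} By (a) there is $g:D\to T\otimes T^*$ with $[gu]=[\id_T^\sharp]$. Write $gu=\theta^\sharp$. Then $\theta$ factors through $u\otimes\id_T$, and it is invertible by 2.2(c). So $\supp T\subset\supp D\subset\bar O$. For the last assertion take $O$ maximal in $\supp T$.

\no{2.5.} Next we examine the cup product.

\vskip3mm
(a) Every indecomposable tilting $F$-module $V$ is a summand of the restriction of a tilting $G$-module.

{\it Proof.} Extend $\underline V$ to an equivariant coherent sheaf $\cM$ on $\g$. The category $D(\g)$ is generated by the objects $M\otimes\cO_\g\langle n\rangle$ with $M$ tilting. So the derived fibre of $\cM$ at $e$ lies in the thick subcategory of $K^b(\Tilt F)$ generated by the modules $M|_F$. Its cohomology in degree $-i$ is $V\otimes\bigwedge^i(\g/[\g,e])^*$, and $\Gm$ has positive weights on $(\g/[\g,e])^*$. Hence its summand of weight zero is $V$. Now (a) follows by considering minimal complexes.

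\vskip3mm
(b) For $T',T\in\cT_Y$, the map $\mu_{T',T}$ is a split injection of $F$-modules.

{\it Proof.} For $T'=D$ this follows from 2.4(b), because $\mu_{D,T}=\cV(u\otimes\id_T)$.

Let $M$ be a tilting $G$-module, and let $C^\bullet$ be the minimal complex of $M^{(1)}\otimes D$. Its terms lie in $\cT_Y$ by 2.3(a). Cup product gives a map of complexes
$$\cV(C^\bullet)\otimes\cV(T)\to\cV(C^\bullet\otimes T).$$
On the $j$-th cohomology it induces the split injection
$$\id\otimes\mu_{D,T}:M(j)\otimes\cV(T)\to M(j)\otimes\cV(D\otimes T).$$
These modules are tilting by 1.4. So the target complex admits a projection onto its cohomology. By 2.2(b), the source complex has zero differential and $\cV(C^j)=M(j)$. Therefore $\mu_{C^j,T}$ is a split injection.

By (a) and 2.2(a), every indecomposable $T'\in\cT_Y$ with $\cV(T')\neq0$ is a summand of such a $C^j$. This proves (b).

\no{2.6.} The following vanishing result is the source of nilpotence.

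\vskip3mm
(a) There is an integer $N$ such that $H^m(\Gm\ltimes G^e,V\langle-m\rangle)=0$ for all $m>N$ and all tilting $F$-modules $V$.

\vskip3mm
In the quantum case take $N=\dim R$. For the rest of 2.6 we are in the modular case. Let $H$ be a maximal torus of $F^\circ$, and let $U_F$ be the maximal unipotent subgroup with negative roots. Let $2\rho^\vee$ be the sum of the positive coroots of $F^\circ$.

\vskip3mm
(b) Every weight $\gamma$ of $H$ on $\g(j)$, $j\ge1$, satisfies $\langle\gamma,2\rho^\vee\rangle\le h-2$. Also, the Coxeter numbers of $F^\circ$ are at most $h$.

{\it Proof.} There is a Borel subalgebra of $\g$ whose nilradical $\mathfrak n$ contains both $\Lie U_F$ and $\g(\ge1)$. Any product of $h-1$ operators $\mathrm{ad}\,x$ with $x\in\mathfrak n$ kills $\mathfrak n$. For $p>3$, the nilpotency class of $\Lie U_F$ is one less than the largest Coxeter number of $F^\circ$, and the second assertion follows. For $p=3$ it is clear, since $G$ is then a product of copies of $SL_2$.

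The $G$-module $\g$ is tilting. So $\g(j)$ is tilting for $F^\circ$, and hence for the $SL_2$ attached to each simple root $\alpha$ of $F^\circ$. Let $y_\alpha\in\Lie U_F$ be the corresponding root vector. If a tilting $SL_2$-module has a weight $\geq p-1$, then it has a summand projective over the Frobenius kernel, on which $y_\alpha^{p-1}\ne0$. This cannot happen for $\g(j)$. So $|\langle\gamma,\alpha^\vee\rangle|<p$ for all weights $\gamma$ of $\g(j)$.

Choose $\gamma$ with $\langle\gamma,2\rho^\vee\rangle$ maximal. A vector $v\neq0$ of this weight is a highest weight vector. A reduced expression of the longest element $w_0$ gives a nonzero vector $y_{\alpha_r}^{(a_r)}\cdots y_{\alpha_1}^{(a_1)}v$ of weight $w_0\gamma$. Each $a_i$ is the pairing of a weight with a simple coroot, so $a_i<p$. Thus the divided powers are nonzero multiples of ordinary powers. It follows that $\langle\gamma,2\rho^\vee\rangle=\sum a_i\le h-2$.

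\vskip3mm
{\it Proof of} (a). We may replace $F$ by $F^\circ$, and $V$ by the induced module of a dominant weight $\nu$. Put $\tilde U=U_F\ltimes R$. By Kempf's vanishing theorem, the group in (a) is the space of $H\times\Gm$-invariants in $H^m(\tilde U,k)\otimes k_{(\nu,m)}$.

The group $\tilde U$ has a series with quotients $\mathbb G_a$, one for each weight $\beta=(\gamma,j)$ of $H\times\Gm$ on $\Lie\tilde U$. The cohomology of such a quotient is the tensor product of an exterior algebra and a polynomial algebra [J1, I.4.27]. The exterior generators have degree 1 and weights $-p^i\beta$, $i\ge0$. The polynomial generators have degree 2 and weights $-p^i\beta$, $i\ge1$.

Suppose the group in (a) is nonzero. By the Hochschild--Serre spectral sequence, there is a nonzero monomial in these generators of degree $m$ and weight $-(\nu,m)$. Define a linear form by
$$\lambda(\gamma,j)=j-\langle\gamma,2\rho^\vee\rangle/p.$$
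For a weight $\beta$ of $\Lie U_F$ we have $j=0$ and $\lambda(\beta)\ge2/p$. For a weight $\beta$ of $\Lie R$, statement (b) and $h\le p-1$ give
$$\lambda(\beta)\ge j-(p-3)/p\ge3j/p.$$
So each generator of degree $d$ and weight $-p^i\beta$ satisfies
$$\lambda(p^i\beta)-d\ \ge\ p^{i-1}j-\delta_{i,0}.$$
Sum this over the factors of the monomial. At most $\dim\tilde U$ of them have $i=0$, so
$$\lambda(\nu,m)-m\ge m/p-\dim\tilde U.$$
The left side is at most 0, because $\nu$ is dominant. Hence (a) holds with $N=p\dim G$.

\no{2.7.} We can now describe the morphisms that the fibre does not detect.

\vskip3mm
(a) Let $X\in\cT_Y$ and let $f:k\to X$ satisfy $[f]=0$. Then $f^{\otimes(N+1)}$ factors through an object of $\cT_Z$.

{\it Proof.} Write $f^{\otimes(N+1)}=g_N\cdots g_1g_0$ with $g_i=f\otimes\id_{X^{\otimes i}}$. Then $g_0=f$, and $\cV(g_i)=\mu([f]\otimes-)=0$ for $i\ge1$.

Let $E_0=\cO$. For $i\geq1$, let $E_i$ be a lift, as in 2.2, of the principal part of $X^{\otimes i}$. By 2.1(a), $g_i$ decomposes into components $g_{i,m}:E_i\to E_{i+1}\{m\}$. All $\pi_*E_i|_U$ are sheaves in degree zero. Hence $\pi_*g_{i,m}|_U$ vanishes for $m<0$, and it induces zero on cohomology sheaves for $m>0$. For $m=0$ it is given by $\cV(g_i)$, or by $[f]$ if $i=0$, so it vanishes as well.

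Therefore a component $\cO\to E_{N+1}\{m\}$ of the composite vanishes on $\pi^{-1}(U)$ if $m\le N$. If $m>N$, its restriction lies in
$$\Hom_{D(U)}(\cO_U,\pi_*E_{N+1}\{m\})=H^m(\Gm\ltimes G^e,\cV(X^{\otimes(N+1)})\langle-m\rangle),$$
which is zero by 2.6(a). So every component factors through an object supported on $\pi^{-1}(Z)$.

By 2.1(c) and 2.3(a), $f^{\otimes(N+1)}$ then factors in $K^b(\cT)$ through a complex with terms in $\cT_Z$. Hence it factors through the term of degree zero.

\no{2.8.} We prove Theorem 1.5(c). Let $\cJ$ be prime. By 1.3, the sets $A$ with $\cT_A\not\subset\Ob\cJ$ are closed under intersection, so there is a smallest one. It is the support of an indecomposable module, hence equal to some $\bar O$ by 2.4(b). This $O$ is the unique orbit for which $\cT_Z\subset\Ob\cJ$ and $\cT_Y\not\subset\Ob\cJ$.

By 2.7(a), $\cJ$ contains every $f:k\to X$ with $X\in\cT_Y$ and $[f]=0$. By 2.2(d) and 2.4(a), there is therefore a unique subfunctor $\cQ$ of $\Hom_F(k,-)$ on $\Tilt(F)$ such that

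\vskip3mm
(a) for $X\in\cT_Y$ and $f:k\to X$, we have $f\in\cJ$ if and only if $[f]\in\cQ$.

\vskip3mm
The ideal $\cQ$ is proper, because $\cT_Y\not\subset\Ob\cJ$. By 2.5(b), $[f]\otimes[f']\in\cQ$ if and only if $[f\otimes f']\in\cQ$. So $\cQ$ is prime. Since $u\notin\cJ$, for any $X\in\cT$ and $f:k\to X$ we have

\vskip3mm
(b) $f\in\cJ$ if and only if $[f\otimes u]\in\cQ$.

\vskip3mm
Thus $(O,\cQ)$ determines $\cJ$. Conversely, let $(O,\cQ)$ be given and define a subfunctor $\cJ$ by (b). Then (a) holds by 2.5(b). In particular $u\notin\cJ$ and $\cT_Z\subset\Ob\cJ$. Also, $f\in\cJ$ if and only if $f\otimes u\in\cJ$.

So $f\otimes f'\in\cJ$ if and only if $(f\otimes u)\otimes(f'\otimes u)\in\cJ$. By (a) and 2.5(b), this means $[f\otimes u]\otimes[f'\otimes u]\in\cQ$. Hence $\cJ$ is prime, and its pair is $(O,\cQ)$. This proves (c) of the theorem.

\no{2.9.} Call a prime ideal $\cJ$ \emph{saturated} if for every $f\notin\cJ$ there is an object in $\Ob\langle f\rangle$ which is not in $\Ob\cJ$.

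\vskip3mm
(a) For any of the categories in 1.2, statement 1.5(a) holds if and only if all primes are saturated. In that case 1.5(b) holds.

{\it Proof.} It is clear that 1.5(a) implies saturation. Conversely, let $\mathcal K$ be the ideal of morphisms factoring through objects of $\Ob\langle f\rangle$. Suppose no power of $f$ lies in $\mathcal K$. Choose an ideal maximal among those containing $\mathcal K$ and no power of $f$. It is prime and not saturated, a contradiction. So some $f^{\otimes n}$ factors through an object $T\in\Ob\langle f\rangle$. Then $T^{\otimes n}$, and hence $T$, lies in $\Ob\langle f^{\otimes n}\rangle$. This gives 1.5(a).

Write $T_f$ for this object. A radical ideal contains $f$ if and only if it contains $\id_{T_f}$, so it is determined by its objects. For a thick ideal $\cI$, consider the morphisms with a power factoring through $\cI$. They form a radical tensor ideal whose objects are those of $\cI$. If $f\otimes g$ lies in it, then $T_f\otimes T_g\in\cI$. So it is prime when $\cI$ is.

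\vskip3mm
(b) Let $\cJ$ correspond to $(O,\cQ)$. If $\cQ$ is saturated, so is $\cJ$.

{\it Proof.} Let $f:k\to X$ lie outside $\cJ$. Replacing $f$ by $f\otimes u$, we may assume $X\in\cT_Y$. Then $[f]\notin\cQ$. So there is $V\notin\Ob\cQ$ such that $x=\id_V^\sharp$ factors through $[f]$. By 2.4(a) there are $X'\in\cT_Y$ and $f':k\to X'$ in $\langle f\rangle$, with $\cV(X')=V\otimes V^*$ and $[f']=x$.

The multiplication of $V\otimes V^*$ sends $x\otimes x$ to $x$. By 2.5(b) and 2.4(a), there is thus $\phi:X'\otimes X'\to X'$ with $[\phi(f'\otimes f')]=x$. Put $\psi=\phi(f'\otimes\id_{X'})\in\langle f\rangle$. Then $[\psi^nf']=x\notin\cQ$ for all $n$, so no power of $\psi$ lies in $\cJ$. The summand of $X'$ on which $\psi$ is invertible lies in $\Ob\langle f\rangle$ and not in $\Ob\cJ$.

\vskip3mm
In the quantum case $\cQ=0$. It is saturated, because every nonzero map $k\to V$ splits. So the theorem is proved in this case.

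\no{2.10.} In the modular case we use induction on $\dim\bG$; the trivial group needs no proof. Let $St_r$ be the $r$-th Steinberg module, with $St_0=k$.

\vskip3mm
(a) If $O\ne0$, then all primes of $\Tilt(F_O)$ are saturated.

{\it Proof.} Let $\tilde F$ be the simply connected cover of the derived group of $F^\circ$. By 2.6(b) and induction, the theorem holds for $\tilde F$. The quotient of $F$ by the image of $\tilde F$ is linearly reductive. So if $f,g$ are $F$-maps with source $k$ and $g=\phi f$ for an $\tilde F$-map $\phi$, then $\phi$ can be replaced by an $F$-map. Thus a relation $f^{\otimes n}\in\langle f^{\otimes2n}\rangle$ over $\tilde F$ also holds over $F$. Now use 1.2(a) and 2.9(a).

\vskip3mm
(b) If $f\ne0$, then $St_r\in\Ob\langle f\rangle$ for large $r$.

{\it Proof.} Let $f:k\to X$ have cokernel $X'$. Since $St_r$ is simple and injective over $\bG_r$, we have
$$\Ext^1_\bG(X'\otimes St_r,St_r)=H^1(\bG/\bG_r,M),\qquad M=\Hom_{\bG_r}(St_r,X'^*\otimes St_r).$$
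The module $M\otimes St_r$ embeds in $X'^*\otimes St_r$. So each dominant weight $p^r\nu$ of $M$ lies below a weight of $X'^*$. For large $r$ this forces $\nu=0$. Then $M$ is trivial, the Ext group vanishes, and $f\otimes\id_{St_r}$ splits.

\vskip3mm
By (b), the zero ideal is saturated, and every other prime $\cJ$ contains some $St_r$ with $r\ge1$. We show by induction on $r$ that $\cJ$ is saturated. Let $(O,\cQ)$ be its pair. If $O\ne0$, apply (a) and 2.9(b).

If $O=0$, then $F=G\cong\bG$ and $\cV$ is the functor of $\bG_1$-invariants. The module $X=St_1\otimes St_r$ lies in $\cT_Y\cap\Ob\cJ$, and $\cV(X)=St_{r-1}$. Choose $X'\in\cT_Y$ with $\cV(X')=\cV(X)^*$. All maps $k\to X\otimes X'$ lie in $\cJ$. By 2.2(d), 2.5(b) and 2.8(a), it follows that $St_{r-1}\in\Ob\cQ$. So $r>1$, and $\cQ$ is saturated by induction. Hence so is $\cJ$, by 2.9(b).

In view of 2.9(a), this completes the proof of Theorem 1.5.

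\section{Some comments}

\noindent{\bf 3.1.} In the modular case, 1.5(c) can be iterated. By the proof of 2.10(a), restriction embeds the tensor ideals of $\Tilt(F)$ into the $F$-stable tensor ideals of $\Tilt(\tilde F)$.

This embedding is onto. Indeed, a map $f:k\to X$ over $\tilde F$ lands in the summand $X_0$ on which the centre acts trivially. This is a tilting $F^\circ$-module, and the induced map $k\to\mathrm{Ind}_{F^\circ}^FX_0$ generates the sum of the conjugates of $\langle f\rangle$. The identification respects products of ideals, and $F$ acts through $F/F^\circ$. So, as for a finite group acting on a commutative ring, the primes of $\Tilt(F)$ are the $F$-orbits of primes of $\Tilt(\tilde F)$.

We can then apply 1.5(c) to $\tilde F$. By 2.10, each prime is reduced to a zero ideal after finitely many steps.

For $SL_n$ with $p>n$, each $\tilde F$ is a product of special linear groups, on which $F$ acts by inner automorphisms. Record the size of a Jordan block at each step. We find that the prime tensor ideals correspond to the finite multisets of sequences $(d_1,d_2,\dots)$ of positive integers, almost all equal to 1, whose products $d_1d_2\cdots$ add up to $n$. For $n=2$ this gives the zero ideal and the chain of ideals in [Co1].

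\no{3.2.} The exponent in 1.5(a) is needed. Let $O$ be the minimal nonzero orbit for $SL_3$, in either case of 1.1, and let $V=\g(1)$. The natural homomorphism $R\to\g(1)$ defines a nonzero class in $H^1(\Gm\ltimes G^e,V\langle-1\rangle)$.

By 2.4(a) and 2.2(d), this class extends to a morphism $f:k\to X$ with $X\in\cT_Y$, $\cV(X)=V$ and $[f]=0$. By 2.7(a), a power of $f$ factors through $\cT_Z$. But $f$ does not, since its lift is nonzero over $U$. So the ideal generated by $\cT_Z$ and its radical are different ideals with the same objects.

\no{Proposition 3.3.} Statement 1.5(a) is false for $SL_4$ in characteristic 2.

{\it Proof.} Let $W$ be the natural module, and let $a_m$ be the sum of all elements of the symmetric group $S_m$. Let $f$ be the action of $a_3$ on $W^{\otimes3}$. By 1.2(a) it suffices to show that $f^{\otimes n}\notin\langle f^{\otimes2n}\rangle$ for all $n\geq1$.

Such a relation would involve only $GL_4$-maps between tensor products of $W$ and $W^*$. By the fundamental theorems of invariant theory [DP, Ha], these maps are spanned by oriented Brauer diagrams with loop value 0, and all relations among the diagrams follow from $a_5=0$. So the relation would hold for every object of dimension 0 killed by $a_5$, in any symmetric category over $k$.

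Take Venkatesh's category [V] of $k[d]/(d^2)$-modules, with $d$ primitive and with symmetry $v\otimes w\mapsto w\otimes v+dw\otimes dv$. Let $P=kx\oplus ky$ with $dx=y$. It has dimension 0.

The image of $a_m$ on $P^{\otimes m}$ is the degree $m$ part of the subalgebra generated by $x,y$ in the shuffle algebra of $P$. In this algebra $y$ is central, $y^2=0$, $x^2=y\otimes y$ and $x^4=6y^{\otimes4}=0$. Hence $a_5$ kills $P^{\otimes5}$. On the other hand,
$$a_3(x\otimes x\otimes x)=y\otimes y\otimes x+y\otimes x\otimes y+x\otimes y\otimes y\ne0.$$

Grade $P$ by $\deg x=0$ and $\deg y=1$, and grade $P^*$ dually. Every diagram acts by a sum of maps of nonnegative degree. The symmetry is the usual flip plus a map of degree 2, and the usual action of $a_3$ on a two-dimensional space is zero. So $a_3$ is nonzero and homogeneous of degree 2 on $P^{\otimes3}$.

Then $a_3^{\otimes n}$ is nonzero of degree $2n$, whereas the ideal generated by $a_3^{\otimes2n}$ has components only in degrees at least $4n$. The proposition follows.

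\no{3.4.} In the quantum case the kernels of functors to abelian tensor categories are prime. Under the hypotheses of [Co2] there are as many of them as nilpotent orbits. By 1.5(c), every prime tensor ideal is then such a kernel.

We have not proved the corresponding statement in the modular case. Nor have we made explicit the inclusions between modular primes belonging to different orbits. For $p\le h$, Proposition 3.3 shows that a classification of prime ideals will in general need more than the objects they contain.

\end{document}
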